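\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks]{hyperref}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gg}{\mathcal{G}(n,m,d_1,d_2)}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Edge universality in random bipartite biregular graphs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting law of the extreme eigenvalues of a random bipartite biregular graph with fixed degrees. The second largest eigenvalue and, when the degrees differ, the smallest positive eigenvalue lie at distance of order $n^{-2/3}$ from the edges of the limiting spectrum. After rescaling they converge to independent Tracy--Widom variables. This sharpens the spectral gap theorem of Brito, Dumitriu and Harris, in which the error is $o(1)$. The proof counts non-backtracking walks of length about $n^{1/3}$, with a truncation that involves only the edges a walk repeats. As an application, about $69\%$ of large biregular graphs with unequal degrees are Ramanujan at both edges. Such graphs therefore exist for every pair of degrees and every large admissible size.
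\end{abstract}
\maketitle

\section{Introduction}

A sparse graph expands well when the nontrivial eigenvalues of its adjacency matrix are small. For $d$-regular graphs the Alon--Boppana bound \cite{Alon} shows that the interval $[-2\sqrt{d-1},2\sqrt{d-1}]$ is asymptotically the best one can hope for. A graph whose nontrivial eigenvalues lie in this interval is called \emph{Ramanujan}.

Friedman \cite{Fri} proved that a random $d$-regular graph on $n$ vertices misses the interval by only $o(1)$, and Bordenave \cite{Bor} gave a second proof. Huang and Yau \cite{HY} reduced the error to a negative power of $n$. Huang, McKenzie and Yau \cite{HMY} then showed that the extreme eigenvalues fluctuate on the scale $n^{-2/3}$ according to the Tracy--Widom law, which had been observed numerically in \cite{MNS}. It follows that about $69\%$ of large $d$-regular graphs are Ramanujan.

\subsection{Bipartite biregular model}

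We prove the corresponding theorem for bipartite biregular graphs. Fix $d_1\ge d_2\ge2$ with $d_1\ge3$. Let $\Gg$ be the uniform distribution on simple bipartite graphs with parts $V_1,V_2$ of sizes $n,m$, in which the vertices of $V_j$ have degree $d_j$. The number of edges is $N=nd_1=md_2$. The adjacency matrix is
\[
A=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}.
\]
Its spectrum consists of $m-n$ zeros and the numbers $\pm\sigma_i$, where $\sqrt{d_1d_2}=\sigma_1\ge\dots\ge\sigma_n$ are the singular values of $X$. Throughout, we write
\[
q_j=d_j-1,\qquad q=\sqrt{q_1q_2},\qquad \lambda_\pm=\sqrt{q_1}\pm\sqrt{q_2}.
\]
Appendix~\ref{sec:symbols} lists the main symbols.

The empirical distribution of the $\sigma_i$ has a limit supported on $[\lambda_-,\lambda_+]$, and Feng and Li \cite{FL} proved the Alon--Boppana bound $\sigma_2\ge\lambda_+-o(1)$. Brito, Dumitriu and Harris \cite{BDH} showed that there are no outliers: with high probability,
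\begin{equation}\label{eq:BDH}
\lambda_--o(1)\le\sigma_n\le\sigma_2\le\lambda_++o(1).
\end{equation}
Theorem~\ref{thm:main} below replaces both error terms by their exact order $n^{-2/3}$ and gives their joint limiting law.

Several later results concern this model or its relatives. Zhu \cite{Zhu} bounded $\sigma_2$ up to a constant factor when the degrees grow. Bordenave and Collins \cite{BC} excluded outliers for random lifts of any fixed graph. The polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} gives polynomial error terms in permutation models; see also Bowen \cite{Bow}. Huang and Xu \cite{HX} proved a local law for random lifts that is valid near regular edges. To our knowledge, neither the order of the errors in \eqref{eq:BDH} nor their distribution was known for general degrees. The theorem of \cite{HMY} corresponds to the case $d_2=2$, as we explain in Section~\ref{sec:hyper}.

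\subsection{Resolvent versus moment method}

The proof in \cite{HMY} analyzes the Green's function by local resampling. We use the moment method instead, and we rely on neither \cite{HMY} nor \eqref{eq:BDH}.

For matrices with independent entries, Soshnikov \cite{Sos1,Sos2} proved edge universality by comparing traces of high powers. Feldheim and Sodin \cite{FS} recast the argument as a count of non-backtracking walks of length about $n^{1/3}$, organized by cubic diagrams. We follow their scheme. The obstacle at fixed degree was identified by Friedman \cite{Fri}: rare dense subgraphs, or \emph{tangles}, dominate the expectation of a long trace. He and Bordenave \cite{Bor} discard the walks that contain tangles, and \cite{BDH} does the same. Discarding them interferes with the cancellation produced by centering the edges, and those arguments work with walks of polylogarithmic length.

Our new ingredient is a truncation that looks only at the edges a walk uses more than once. These are the edges responsible for the large contribution of a tangle. The cancellation comes from the edges used exactly once, and the truncation leaves it intact. Combined with an operator norm bound for the repeated part of a walk, this lets us reach length $n^{0.35}$.

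\subsection{Structure of the paper}

Section~\ref{sec:B} expresses traces of the non-backtracking matrix through the $\sigma_i$, and Section~\ref{sec:main} states the main result. Section~\ref{sec:prelim} introduces the configuration model and the sparsity property on which the truncation is based. The main result is proved in Section~\ref{sec:proof}. We apply it to Ramanujan bigraphs in Section~\ref{sec:ram}, and to regular graphs and hypergraphs in Section~\ref{sec:hyper}.

\section{Non-backtracking matrix $B$}\label{sec:B}

Let $G$ be a $(d_1,d_2)$-regular bipartite graph, possibly with multiple edges. A walk is \emph{non-backtracking} if it never uses the same edge twice in succession. For a closed walk we also require this of the last and first edges. The matrix $B$ is indexed by oriented edges, with $B_{ef}=1$ if $e$ followed by $f$ is a non-backtracking walk and $B_{ef}=0$ otherwise. Thus $\frac12\Tr B^{2k}$ counts the closed non-backtracking walks of length $2k$ that start in $V_1$. We remove the trivial eigenvalues $\pm q$ of $B$ and set
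\[
Z_k=q^{-k}\left(\tfrac12\Tr B^{2k}-q^{2k}\right),\qquad k\ge1.
\]

\subsection{Connecting the spectra of $A$ and $B$}

\begin{theorem}[Ihara--Bass formula \cite{Bass,WF}]\label{thm:ihara}
Let $\mathrm{Deg}$ be the diagonal matrix of degrees. Then
\[
\det(\lambda I-B)=(\lambda^2-1)^{N-n-m}\det(\lambda^2I-\lambda A+\mathrm{Deg}-I).
\]
The identity remains true if the edges carry signs $\pm1$, provided each entry of $A$ is multiplied by the sign of its edge and $B_{ef}$ by the sign of $f$.
\end{theorem}

Let $T_k$ be the Chebyshev polynomial of the first kind, and put
\[
y_i=\frac{\sigma_i^2-q_1-q_2}{2q},\qquad \zeta_k=(m-n)(-q_2/q)^k+(N-n-m)q^{-k}.
\]
The points $\sigma_i=\lambda_\pm$ correspond to $y_i=\pm1$.

\begin{lemma}\label{lem:cheb}
We have $Z_k=2\sum_{i=2}^nT_k(y_i)+\zeta_k+q^{-k}$.
\end{lemma}
\begin{proof}
Taking a Schur complement in Theorem~\ref{thm:ihara} gives
\begin{equation}\label{eq:charpoly}
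\det(\lambda I-B)=(\lambda^2-1)^{N-n-m}(\lambda^2+q_2)^{m-n}\prod_{i=1}^n(\lambda^4-2qy_i\lambda^2+q^2).
\end{equation}
The $i$th factor vanishes at $\lambda^2=qz_i^{\pm1}$, where $z_i+z_i^{-1}=2y_i$. Now use $z_i^k+z_i^{-k}=2T_k(y_i)$ and $z_1=q$.
\end{proof}

\section{Main result}\label{sec:main}

Let $\fa_1>\fa_2>\cdots$ be the Airy point process with $\beta=1$, which is the scaling limit of the largest eigenvalues of the Gaussian orthogonal ensemble. The distribution function $F_1$ of $\fa_1$ is the Tracy--Widom law \cite{TW}. It is continuous, and $F_1(0)\approx0.832$. Let $(\fa_i^+)$ and $(\fa_i^-)$ be independent copies of this process. Define
\[
c_j=\frac{q_j-1}{\sqrt{q_j}},\qquad c_\pm=c_1\pm c_2,\qquad K_\pm=\left(\frac{N}{c_\pm^2}\right)^{1/3},
\]
and, for $1\le i\le n-1$,
\[
x_i^+=\frac{K_+^2}{q}\left(\sigma_{i+1}^2-\lambda_+^2\right),\qquad
x_i^-=\frac{K_-^2}{q}\left(\lambda_-^2-\sigma_{n+1-i}^2\right).
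\]
We use $K_-$ and $x_i^-$ only when $d_1>d_2$. All limits are taken as $n\to\infty$ with $d_2\mid nd_1$, and $\Rightarrow$ denotes convergence in distribution.

\begin{theorem}[Edge universality]\label{thm:main}
Fix $d_1\ge d_2\ge2$ with $d_1\ge3$, and let $G\sim\Gg$. For every fixed $j$,
\[
(x_1^+,\dots,x_j^+)\Rightarrow(\fa_1^+,\dots,\fa_j^+).
\]
If $d_1>d_2$, then jointly with this,
\[
(x_1^-,\dots,x_j^-)\Rightarrow(\fa_1^-,\dots,\fa_j^-).
\]
The same holds for the configuration model conditioned to have no cycle of length at most $2j_0$, for any fixed $j_0\ge0$.
\end{theorem}

\begin{remark}
When $d_1=d_2$ the lower edge $\lambda_-=0$ is a hard edge, and we make no claim about it. We also do not obtain a rate of convergence.
\end{remark}

The next statement gives the sharp form of the eigenvalue bounds in Theorems 3 and 4 of \cite{BDH}. Write $|\lambda_2(B)|$ for the largest modulus of a nontrivial eigenvalue of $B$.

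\begin{corollary}[Spectral gap]\label{cor:gap}
Let $G\sim\Gg$.
\begin{enumerate}[(i)]
\item The second largest eigenvalue of $A$ satisfies $2\lambda_+q^{-1}K_+^2(\sigma_2-\lambda_+)\Rightarrow\fa_1^+$.
\item If $d_1>d_2$, then $2\lambda_-q^{-1}K_-^2(\lambda_--\sigma_n)\Rightarrow\fa_1^-$, jointly with (i).
\item The non-backtracking matrix satisfies
\[
N^{1/3}\left(\frac{|\lambda_2(B)|}{\sqrt q}-1\right)\Rightarrow\frac12\max_{\pm}\,c_\pm^{2/3}\sqrt{\max(\fa_1^\pm,0)}.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Parts (i) and (ii) follow from Theorem~\ref{thm:main} by factoring the differences of squares. By \eqref{eq:charpoly}, we have $|\lambda_2(B)|=\sqrt q\,e^{\phi/2}$, where $\phi\ge0$ and $\cosh\phi=\max(1,y_2,-y_n)$. Part (iii) follows because $y_2=1+x_1^+/(2K_+^2)$ and $-y_n=1+x_1^-/(2K_-^2)$. If $d_1=d_2$, then $-y_n\le1$ and $c_-=0$, so the lower edge plays no role.
\end{proof}

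\section{Preliminaries}\label{sec:prelim}

From now on $n$ is large. The letters $C,c$ denote positive constants that may depend on the degrees and on the other fixed parameters of a statement. We set $k_*=\lfloor n^{0.35}\rfloor$.

\subsection{The configuration model}\label{sec:config}

Attach $d_j$ half-edges to each vertex of $V_j$, and match the $N$ half-edges of $V_1$ uniformly to the $N$ half-edges of $V_2$. Below, $G$ is the resulting multigraph, and $\P$ and $\E$ refer to this model. Conditioned on having no cycle of length two, $G$ has law $\Gg$.

By the standard factorial moment calculation \cite{Bol}, the numbers of cycles of lengths $2i\le2j_0$ converge to independent Poisson variables with means $q^{2i}/(2i)$. With high probability, every closed non-backtracking walk of length at most $2j_0$ winds around one such cycle. Hence
\[
Y=\sum_{j=1}^{j_0}\tfrac12\Tr B^{2j}\Rightarrow Y_\infty,
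\]
where $Y_\infty$ is integer valued, has all exponential moments, and satisfies $\P(Y_\infty=0)>0$. The conditioning in Theorem~\ref{thm:main} is on the event $Y=0$.

For half-edges $a,b$ on opposite sides, let $M_{ab}$ be the indicator that they are matched, and let $\bar M_{ab}=M_{ab}-1/N$. Both matrices vanish for half-edges on the same side. A \emph{step} is an ordered pair of half-edges on opposite sides.

A \emph{circuit} of length $2k$ is a sequence of steps $\gamma=((a_t,b_t))_{t=1}^{2k}$ such that $a_1$ is attached to $V_1$ and, for each $t$ modulo $2k$, the half-edges $b_t$ and $a_{t+1}$ are distinct and attached to the same vertex. A circuit need not be present in $G$.

We have $B=M\mathcal N$, where $\mathcal N$ joins distinct half-edges at the same vertex. Both factors preserve the space of vectors that are constant on each side, as well as its orthogonal complement. On the first space $B^2=q^2I$ and $\bar M=0$. On the second $\bar M=M$. Therefore
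\begin{equation}\label{eq:Z}
Z_k=q^{-k}\sum_\gamma\prod_{t=1}^{2k}\bar M_{a_tb_t},
\end{equation}
where the sum is over all circuits of length $2k$.

\subsection{Tame graphs}

We view a partial matching of half-edges as a multigraph on $V_1\cup V_2$. Let $L=\lfloor\frac34\log_qn\rfloor$ and $C_0=2^7(19d_1)^6$.

\begin{definition}
A partial matching is \emph{tame} if, for each $1\le t\le L$, any two vertices (possibly equal) are joined by at most $C_0t^6$ non-backtracking walks of length $t$.
\end{definition}

Subsets of tame matchings are tame. We will use the following observation twice.
\begin{itemize}
\item[$(*)$] If a partial matching has $s$ vertices of degree at least three, then the non-backtracking walks of length $t\ge1$ from a given vertex have at most $d_1(s+1)t$ endpoints.
\end{itemize}
Indeed, consider the last time before $t$ at which the walk is at such a vertex, or time $0$ if there is none. That time, the vertex occupied, and the edge by which the walk leaves it determine the endpoint.

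\begin{lemma}\label{lem:tame}
$G$ is tame with probability $1-O(n^{-1/2})$.
\end{lemma}
\begin{proof}
We use breadth-first exploration, as in \cite{LS,Bor}. Starting from one or two vertices, reveal one at a time the partners of all half-edges at distance less than $\rho$, where $q^\rho=o(n)$. At most $Cq^\rho$ pairs are revealed. Each has conditional probability at most $Cq^\rho/n$ of ending at a vertex already discovered. The probability of at least $j$ such collisions is therefore at most $(Cq^{2\rho}/n)^j$.

First take $\rho_1=\lfloor\frac18\log_qn\rfloor$ and $j=2$. With probability $1-O(n^{-1/2})$, the graph explored from each single vertex has at most one cycle. In such a graph, a non-backtracking walk with given endpoints and length is determined by the direction in which it follows the cycle. So at most two non-backtracking walks of a given length $t\le\rho_1$ join any two vertices.

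Next take $\rho_2=\lceil L/2\rceil$ and $j=10$. With probability $1-O(n^{-1/2})$, the graph explored from each pair $x,x'$ has at most nine independent cycles. This graph contains the union $F$ of all non-backtracking walks of length $t\le L$ from $x$ to $x'$. Only $x$ and $x'$ can be leaves of $F$, so $F$ has at most $18$ vertices of degree at least three. Cut such a walk into at most seven pieces of length at most $\rho_1$. By $(*)$ each cut point has at most $19d_1t$ possible positions. Given the cut points, each piece has at most two possibilities.
\end{proof}

The next lemma will control the repeated part of a long walk. Its bound depends on the number of branch points and not on $n$. The positivity argument in the proof is of the kind used in \cite{FM,BBK}.

\begin{lemma}\label{lem:norm}
Let $D$ be a tame partial matching with at most $k_*$ edges and with $s$ vertices of degree at least three. Let $A_t(x,x')$ be the number of non-backtracking walks of length $t$ from $x$ to $x'$ in $D$, with $A_0=I$. Then
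\[
W_D=\sum_{t\ge0}q^{-t/2}A_t\qquad\text{satisfies}\qquad\|W_D\|\le C\log^2(s+2).
\]
\end{lemma}
\begin{proof}
Let $\omega_t$ be the largest row sum of $A_t$. Then $\|A_t\|\le\omega_t$ and $\omega_{t+t'}\le\omega_t\omega_{t'}$. Tameness and $(*)$ give $\omega_t\le C(s+1)t^7$ for $1\le t\le L$. Since $D$ touches at most $2k_*$ vertices, we also have $\omega_L\le2k_*C_0L^6\le q^{0.48L}$. Hence
\begin{equation}\label{eq:omega}
\|A_t\|\le C(s+1)(t+1)^7q^{0.48t}\qquad\text{for all }t\ge0.
\end{equation}
In particular, $W(u)=\sum_tu^tA_t$ converges for $0\le u\le u_0:=q^{-1/2}$.

Let $\mathrm{Deg}$ be the degree matrix of $D$, and put $\Theta(u)=I+u^2(\mathrm{Deg}-I)$. The recurrences $A_1^2=A_2+\mathrm{Deg}$ and $A_tA_1=A_{t+1}+A_{t-1}(\mathrm{Deg}-I)$ for $t\ge2$ give
\[
W(u)\,(\Theta(u)-uA_1)=(1-u^2)I.
\]
Thus $\Theta(u)-uA_1$ is invertible for $0\le u\le u_0$. It equals $I$ at $u=0$, so it is positive definite on the whole interval. As $D$ is bipartite, this implies $\|u_0\Theta(u_0)^{-1/2}A_1\Theta(u_0)^{-1/2}\|\le1$.

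Now let $u^2=e^{-\eta}u_0^2$ with $0<\eta\le1$. The ratio $(1+u^2z)/(1+u_0^2z)$ is decreasing in $z\ge-1$. So on $V_j$ the entries of $\Theta(u)$ are at least $(1+u^2q_j)/(1+u_0^2q_j)$ times those of $\Theta(u_0)$. Applying this to the off-diagonal block of $A_1$, we obtain
\[
\|u\Theta(u)^{-1/2}A_1\Theta(u)^{-1/2}\|^2\le\frac{u^2}{u_0^2}\prod_{j=1}^2\frac{1+u_0^2q_j}{1+u^2q_j}
=\frac{q_1+q_2+2q}{q_1+q_2+2q\cosh\eta}\le1-c\eta^2.
\]
Since $\Theta(u)\ge(1-u_0^2)I$, it follows that $\|W(u)\|\le C\eta^{-2}$.

Take $\eta=1/t_0$ with $t_0=C\log(s+2)$. The matrix $\sum_{t\le t_0}u_0^tA_t$ is bounded entrywise by $e^{1/2}W(u)$, so its norm is at most $Ct_0^2$. By \eqref{eq:omega}, the terms $t>t_0$ contribute $O(1)$ if the constant in $t_0$ is large enough.
\end{proof}

\subsection{The Airy point process}\label{sec:airy}

We regard point processes as locally finite measures on $(-\infty,\infty]$, with the vague topology. To identify our limit we use the following theorem of Soshnikov \cite{Sos2}; see also \cite[Theorem I.2.3]{FS}.

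\begin{theorem}\label{thm:sos}
Let $\sigma_1,\dots,\sigma_n$ be the singular values of an $n\times n$ matrix of independent uniform signs. The process with points $(\sigma_i^2-4n)/(2^{4/3}n^{1/3})$ converges in distribution to $(\fa_i)$.
\end{theorem}

We also use that the number of $\fa_i$ in a half-line $[x,\infty)$ has all exponential moments. By the decimation identity of Forrester and Rains \cite{FR}, this number is stochastically dominated by $1+2\nu$, where $\nu$ is the corresponding number for the determinantal Airy process. The variable $\nu$ is a sum of independent Bernoulli variables and has finite mean.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Outline}

We will compute the joint moments of the Laplace transforms
\[
\Lambda^\eps(s)=\sum_{i=1}^{n-1}\exp(sx_i^\eps),\qquad s>0,\quad\eps\in\{+,-\},
\]
on an event of high probability. By Lemma~\ref{lem:cheb}, each of them is essentially a weighted sum of the $Z_k$ with $k$ of order $n^{1/3}$.

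In Section~\ref{sec:trunc} we define variables $\tilde Z_k$ that equal $Z_k$ when $G$ is tame. In Sections~\ref{sec:exp} and~\ref{sec:count} we expand their moments over tuples of circuits and bound the contribution of each excess. Section~\ref{sec:lead} shows that only cubic diagrams survive in the limit, and that the degrees enter only through $K_\pm$. Section~\ref{sec:laplace} passes to $\Lambda^\eps$ and handles the conditioning on $Y=0$. In Section~\ref{sec:sign} the same limit is found for a matrix of independent signs, which identifies it by Theorem~\ref{thm:sos}.

\subsection{Truncated traces}\label{sec:trunc}

Expand each factor of \eqref{eq:Z} as $M_{a_tb_t}-1/N$. For a circuit $\gamma$ of length $2k$ and a set $I\subset[2k]$, let $D(\gamma,I)$ be the set of unordered pairs $\{a_t,b_t\}$ that occur for \emph{at least two} indices $t\in I$. Define
\[
\tilde Z_k=q^{-k}\sum_\gamma\ \sum_{I:\,D(\gamma,I)\text{ tame}}\left(-\frac1N\right)^{2k-|I|}\prod_{t\in I}M_{a_tb_t}.
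\]
If the last product is nonzero, then $D(\gamma,I)\subset G$. Consequently
\begin{equation}\label{eq:agree}
\tilde Z_k=Z_k\quad\text{for all $k$, whenever $G$ is tame.}
\end{equation}

\subsection{Expectation bounds}\label{sec:exp}

Fix $p,p'\ge0$, not both zero, and fix positive integers $j_1,\dots,j_{p'}$. We study
\begin{equation}\label{eq:moment}
\E\left[\tilde Z_{k_1}\cdots\tilde Z_{k_p}\,\tilde Z_{j_1}\cdots\tilde Z_{j_{p'}}\right],\qquad k_1,\dots,k_p\le k_*.
\end{equation}
Expanding gives a sum over $p+p'$ circuits $\gamma_i$ and a set $I$ of their steps. Steps at different positions are regarded as different. We call the first $p$ circuits \emph{main} and the others \emph{auxiliary}. The auxiliary circuits have bounded length and serve only to handle $Y$.

Let $J\subset I$ consist of the steps whose unordered pair occurs at least twice in $I$, counting all circuits together. The sets $D_i=D(\gamma_i,I)$ depend only on $J$. We group the sum according to $J$.

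\begin{definition}
A \emph{term} $\tau$ is a tuple of circuits together with a set $J$ of their steps, subject to three conditions:
\begin{itemize}
\item every pair that occurs in $J$ occurs at least twice in $J$;
\item these pairs form a partial matching $R$;
\item for each $i$, the set $D_i\subset R$ of pairs that occur at least twice among the steps of $\gamma_i$ in $J$ is tame.
\end{itemize}
Steps outside $J$ are \emph{free}. A free step is \emph{isolated} if no other step uses either of its half-edges.
\end{definition}

Then \eqref{eq:moment} equals $\sum_\tau w(\tau)$, where $w(\tau)$ is the sum of the expectations over all $I$ that give rise to $J$. The next lemma is a variant of the estimate for centered matchings in \cite{Bor}.

\begin{lemma}\label{lem:weight}
Suppose $\tau$ has $\ell$ steps in total, of which $f_0$ are isolated free steps and $f_1$ are other free steps. Put $h=|R|+f_0+f_1$. Then
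\[
|w(\tau)|\le C\,q^{-\ell/2}N^{-h}\,2^{f_1}n^{-f_0/4}.
\]
If there are no free steps, then $w(\tau)=(1+o(1))\,q^{-\ell/2}N^{-h}$, uniformly in $\tau$.
\end{lemma}
\begin{proof}
Let $U$ be a sum of $N+1$ independent exponential variables of mean one. A partial matching with $j$ edges lies in $G$ with probability $(N-j)!/N!=\E U^{-j}$. Hence
\[
w(\tau)=q^{-\ell/2}\,\E\sum_F\left(-\frac1N\right)^{f_0+f_1-|F|}U^{-|R|-|F|}.
\]
Here $F=I\setminus J$ ranges over the sets of free steps that share no half-edge with each other or with $R$. The truncation puts no further condition on $F$.

Isolated steps can be included or omitted at will, so they produce the factor $(1/U-1/N)^{f_0}$. The sum over the other free steps is at most $(1/U+1/N)^{f_1}$ in absolute value. Therefore
\[
|w(\tau)|\le q^{-\ell/2}N^{-h}2^{f_1}\,\E\left[\max(1,N/U)^h\,|1-U/N|^{f_0}\right].
\]
Since $h\le Ck_*=o(\sqrt N)$, we have $\E(N/U)^j=1+o(1)$ uniformly for $j\le2h$. This proves the last assertion. Bernstein's inequality gives $\E|1-U/N|^{2f_0}\le(Cf_0/N)^{f_0}\le n^{-f_0/2}$. The bound now follows from the Cauchy--Schwarz inequality.
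\end{proof}

\subsection{Path counting}\label{sec:count}

To a term we associate a multigraph $H$ on the vertices it visits. This graph has one edge for each element of $R$ and a separate edge for each free step, so it has $h$ edges. Each circuit is a closed non-backtracking walk in $H$. All degrees in $H$ are therefore at least two, and the \emph{excess} $g=|E(H)|-|V(H)|$ is nonnegative.

Let $S$ consist of the vertices of degree at least three and the starting vertices of the circuits. Put $v=|S|$. Cutting $H$ at $S$ divides it into $r=g+v$ paths, which we call \emph{chains}. A chain may begin and end at the same vertex. Since $\sum_x(\deg x-2)=2g$, we have
\begin{equation}\label{eq:deg}
\sum_{\deg x\ge3}\deg x\le6g,\qquad v\le2g+p+p'.
\end{equation}

Each circuit is a sequence of traversals of whole chains. So there are two kinds of chain. A \emph{free} chain consists of free steps and is traversed once; all its steps, except possibly the first and last, are isolated. A \emph{bound} chain lies in $R$ and is traversed at least twice.

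Call a bound chain \emph{main} if no auxiliary circuit traverses it, and let $r'$ be the number of main chains. A main chain can end only at a vertex of degree at least three or at the starting vertex of a main circuit. Counting ends and using \eqref{eq:deg} gives
\begin{equation}\label{eq:rprime}
r'\le3g+p.
\end{equation}
If equality holds, then all degrees are at most three, the main circuits start at distinct vertices of degree two, and every chain at these starting vertices or at a vertex of degree three is main. In that case each auxiliary circuit lies in a component of $H$ that is a cycle and contains no main circuit.

\begin{lemma}\label{lem:count}
For $1\le k\le k_*$, let $\Sigma_g(k)$ be the sum of $|w(\tau)|$ over all terms of excess $g$ with $k_1,\dots,k_p\le k$. Then
\[
\Sigma_g(k)\le Ck^p\left(\frac{Ck^3}{n}\right)^g(g+1)^{-1.9g}.
\]
For fixed $g$, the terms with $r'<3g+p$, and those with a main chain of length at most $\log^2n$, contribute $O(n^{-g}k^{3g+p-1}\log^2n)$.
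\end{lemma}
\begin{proof}
Call a traversal of a chain \emph{heavy} if the same circuit has already traversed that chain twice. Every bound chain has at least two traversals that are not heavy. Writing $\ell$ for the length of the chain concerned, Lemma~\ref{lem:weight} gives
\begin{equation}\label{eq:factor}
|w(\tau)|\le C\prod_{\text{bound chains}}(Nq)^{-\ell}\prod_{\text{heavy traversals}}q^{-\ell/2}\prod_{\text{free chains}}4N^{-\ell}q^{-\ell/2}n^{-\max(\ell-2,0)/4}.
\end{equation}
An interior vertex of a chain in $V_j$, with its two half-edges, can be chosen in at most $Nq_j$ ways. So a chain of length $\ell$ with given endpoints has at most $CN^{\ell-1}q^\ell$ realizations. Fix $v$, $r'$ and the number $r_b$ of bound chains. We build a term in three stages.

\emph{Stage 1: the bound chains.} There are at most $N^v/v!$ choices for $S$. The ends of the bound chains form $r_b$ disjoint pairs of half-edges at $S$. The number of such sets of pairs is at most
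\[
(d_1v)^{2r_b}/r_b!\le(d_1v)^{r_b}e^{d_1v}.
\]
Choose which of these chains are main, in at most $2^r$ ways. The other bound chains are bounded in number and length. The lengths of the main chains sum to at most $2pk$, so they can be chosen in at most $(2pk)^{r'}/r'!$ ways. Summing the first product in \eqref{eq:factor} over the interiors gives $C/N$ for each bound chain. The matching $R$ is now fixed.

\emph{Stage 2: the pattern.} Choose the tame sets $D_i$, each of which is a union of bound chains and has at most $k_*$ edges. There are at most $2(p+p')r$ traversals that are not heavy. Specify how many of them belong to each circuit and which of them are free. Altogether there are at most $C^r$ choices.

\emph{Stage 3: the circuits.} The circuit $\gamma_i$ alternates between traversals that are not heavy and possibly empty runs of heavy traversals. Hence the sum of the remaining factors of \eqref{eq:factor} over the possible $\gamma_i$ is at most the trace of a product of nonnegative matrices indexed by $S$. There are three kinds of matrix.
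\begin{itemize}
\item A traversal of a bound chain that is not heavy gives the matrix counting bound chains from $x$ to $x'$. This matrix is symmetric with row sums at most $d_1$, so its norm is at most $d_1$.
\item A free chain is chosen at the moment it is traversed. Summing its factor in \eqref{eq:factor} over its length and realization gives at most $C/N$ for any given endpoints. The matrix has norm at most $Cv/N$.
\item A run of heavy traversals of total length $t$ is a non-backtracking walk in $D_i$, with weight $q^{-t/2}$. It gives the restriction of $W_{D_i}$ to $S$. All vertices of degree at least three in $D_i$ lie in $S$, so by Lemma~\ref{lem:norm} the norm is at most $C\log^2(v+2)$.
\end{itemize}
A trace is at most $v$ times the product of the norms. So Stage 3 contributes at most $C^r(v/N)^{r-r_b}(\log(v+2))^{Cr}$.

We multiply the three stages and use $r=g+v$, $v^v/v!\le e^v$ and \eqref{eq:deg}. The result is at most
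\begin{equation}\label{eq:total}
C^r\,\frac{N^v}{v!}\left(\frac vN\right)^r(\log(v+2))^{Cr}\,\frac{(2pk)^{r'}}{r'!}
\le C^{g+1}N^{-g}(g+1)^{1.1g}\,\frac{(2pk)^{r'}}{r'!}.
\end{equation}
Terms exist only if $g\le h\le Ck$. Together with \eqref{eq:rprime}, this bounds the last fraction by $(Ck)^{3g+p}/(3g+p)!$. Summing over the $O((g+1)^3)$ values of $v,r_b,r'$ proves the first assertion. For the second, note that the terms in question allow only $O(k^{3g+p-1}\log^2n)$ choices of lengths in Stage 1.
\end{proof}

\subsection{The leading terms}\label{sec:lead}

Given $s>0$ and a sign $\eps$, put $K=K_\eps$, $\theta=2sK^2$, and
\[
\alpha_k=\frac1{2\pi}\int_{-\pi}^\pi e^{\theta(\cos\phi-1)}\cos(k\phi)\,d\phi.
\]
The numbers $\alpha_k$, $k\in\mathbb Z$, form the law at time $\theta$ of the continuous-time simple random walk. The local limit theorem and the standard Gaussian bound give, uniformly for $0\le k\le k_*$,
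\begin{equation}\label{eq:llt}
K\alpha_k=\varphi_s(k/K)+o(1),\qquad K\alpha_k\le Ce^{-c(k/K)^2},\qquad\text{where }\varphi_s(t)=\frac{e^{-t^2/4s}}{\sqrt{4\pi s}}.
\end{equation}
Define
\[
\mathcal L^\eps(s)=\sum_{k=1}^{k_*}\eps^k\alpha_k\tilde Z_k.
\]

The limit is described by diagrams, which are those of \cite{FS} with the pendant edges removed.

\begin{definition}
A \emph{$p$-diagram} is a multigraph, with loops allowed, together with $p$ labelled closed non-backtracking walks that traverse each edge exactly twice in total. The walks start at $p$ distinct vertices of degree two, and all other vertices have degree three. Diagrams are taken up to isomorphism.
\end{definition}

A $p$-diagram of excess $g$ has $2g$ cubic vertices and $3g+p$ edges. It has no nontrivial automorphisms, since the walks cover it. Let $\mu_{i\kappa}$ be the number of times that walk $i$ traverses edge $\kappa$. For $\bs=(s_1,\dots,s_p)$ set
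\[
\Phi(\bs)=\sum_{p\text{-diagrams}}\ \int_{(0,\infty)^{3g+p}}\prod_{i=1}^p\varphi_{s_i}\Big(\sum_\kappa\mu_{i\kappa}z_\kappa\Big)\,dz,\qquad\Phi(\emptyset)=1.
\]
This function does not depend on the degrees. Given signs $\eps_1,\dots,\eps_p$, let $\bs^\pm$ be the list of those $s_i$ with $\eps_i=\pm$.

\begin{proposition}\label{prop:moments}
The series $\Phi$ converges, and
\[
\E\left[\prod_{i=1}^p\mathcal L^{\eps_i}(s_i)\prod_{i=1}^{p'}\tilde Z_{j_i}\right]\to\Phi(\bs^+)\,\Phi(\bs^-)\,b(j_1,\dots,j_{p'}),
\]
where $b$ depends only on the $j_i$ and the degrees, and $b(\emptyset)=1$.
\end{proposition}
\begin{proof}
Group the terms by their excess $g$ and by $t=\lceil n^{-1/3}\max_ik_i\rceil$, with $t=1$ if $p=0$. By \eqref{eq:llt} and Lemma~\ref{lem:count}, each group contributes at most
\[
Ce^{-ct^2}t^p(Ct^3)^g(g+1)^{-1.9g}
\]
in absolute value. The sum of this over $g$ is at most $Ct^p\exp(Ct^{1.6}-ct^2)$, which is summable in $t$. By dominated convergence we may fix $g$ and restrict to bounded $t$.

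\emph{Reduction to diagrams.} By the second part of Lemma~\ref{lem:count}, we may assume that $r'=3g+p$ and that all main chains are longer than $\log^2n$. Then $H$ has the structure described after \eqref{eq:rprime}.

Suppose the main chains are traversed $2r'+j$ times in total, with $j\ge1$. There are at most $C^{j}$ possibilities for the shape of $H$ and the order of the traversals. The weight gains a factor of at most $q^{-j(\log^2n)/2}$, so these terms are negligible. A free auxiliary cycle consists of isolated steps, and is negligible by Lemma~\ref{lem:weight}.

In the remaining terms there are no free steps, and the main circuits form a $p$-diagram with subdivided edges. Conversely, the tameness condition holds for every such configuration, because each component is a cycle or has girth greater than $2L$. Such a term is specified uniquely by the following data:
\begin{itemize}
\item the diagram, and the side $V_1$ or $V_2$ of each cubic vertex;
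\item the lengths $\ell_\kappa$ of the chains, whose parities are fixed by the sides;
\item the shape of the auxiliary part;
\item an injective placement of the vertices and half-edges.
\end{itemize}
Since $h^2=o(n)$, the number of placements is $1+o(1)$ times a product over vertices. A vertex of degree two in $V_j$ gives $Nq_j$, and a cubic one gives $Nq_j(q_j-1)$. In particular, the auxiliary cycles contribute a separate factor. It is a finite sum that converges to a constant $b$ not depending on the main circuits.

By Lemma~\ref{lem:weight}, each edge of the main part has weight $(Nq)^{-1}$. Assign the factor $q_j^{-1/2}$ of $q^{-1}$ to its endpoint in $V_j$. A vertex of degree two then gives $N$, and a cubic vertex in $V_j$ gives $Nc_j$. So the placements have total weight
\begin{equation}\label{eq:vertex}
(1+o(1))\,N^{-g}\prod_{x\text{ cubic}}c_{j(x)},\qquad\text{where }x\in V_{j(x)}.
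\end{equation}

\emph{Summing over lengths and sides.} It remains to multiply \eqref{eq:vertex} by $\prod_i\eps_i^{k_i}\alpha_{k_i}$, where $k_i=\frac12\sum_\kappa\mu_{i\kappa}\ell_\kappa$, and to sum. By \eqref{eq:llt}, the sum over lengths is a Riemann sum.

If a chain is shared by two circuits of opposite signs, then increasing its length by two changes the sign of the summand. The Riemann sum is then alternating and contributes $o(1)$.

Otherwise, the diagram is the disjoint union of a diagram for the $+$ circuits and one for the $-$ circuits, since any two passages through a vertex share a chain. Consider either part, with sign $\eps$, excess $g_\eps$ and $p_\eps$ circuits. In it, $\sum_ik_i$ is the number of edges of the subdivided graph. This equals the sum of the degrees in $V_2$, so it has the parity of the number of cubic vertices in $V_2$. The sum over sides therefore gives
\[
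N^{-g_\eps}(c_1+\eps c_2)^{2g_\eps}=K_\eps^{-3g_\eps}.
\]
For each choice of sides, the variables $z_\kappa=\ell_\kappa/(2K_\eps)$ run over a grid of mesh $1/K_\eps$. So the sum over lengths is asymptotic to $K_\eps^{3g_\eps+p_\eps}K_\eps^{-p_\eps}$ times the integral in $\Phi$, restricted to the given range of $t$. The powers of $K_\eps$ cancel, and removing the restrictions on $t$ and $g$ proves the formula. When all signs are $+$ and $p'=0$, the bound at the start of the proof also shows that $\Phi$ is finite.
\end{proof}

\subsection{Laplace transforms}\label{sec:laplace}

\begin{lemma}\label{lem:laplace}
There is an event $\Omega$ with $\P(\Omega)\to1$ on which $G$ is tame and, for each fixed $s$ and $\eps$,
\[
\Lambda^\eps(s)=\mathcal L^\eps(s)+\frac1{2\sqrt\pi}s^{-3/2}+o(1),
\]
uniformly on $\Omega$.
\end{lemma}
\begin{proof}
Let $k_0=2\lceil n^{1/3}/2\rceil$. Lemma~\ref{lem:count} with $p=2$ gives $\E\tilde Z_{k_0}^2\le Cn^{2/3}$. Let $\Omega$ be the event that $G$ is tame and $\tilde Z_{k_0}\le n$. Then $\P(\Omega)\to1$ by Lemma~\ref{lem:tame}.

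Since $k_0$ is even, $T_{k_0}\ge-1$ on the real line and $\zeta_{k_0}\ge0$. By \eqref{eq:agree} and Lemma~\ref{lem:cheb}, on $\Omega$ we have $2T_{k_0}(y_i)\le3n$ for all $i\ge2$. Hence $|y_i|\le\cosh\delta$, where $\delta=2n^{-1/3}\log n$.

Next, $\Lambda^\eps(s)=\sum_{i\ge2}e^{\theta(\eps y_i-1)}$, and for all real $y$,
\[
e^{\theta(\eps y-1)}=\alpha_0+2\sum_{k\ge1}\eps^k\alpha_kT_k(y).
\]
On $\Omega$, the terms $k>k_*$ contribute to $\Lambda^\eps(s)$ at most
\[
2n\sum_{k>k_*}\alpha_ke^{\delta k}\le2n\exp\big(-\delta k_*+\theta(\cosh2\delta-1)\big)\le2n\exp\big(-n^{1/60}+C\log^2n\big).
\]
So Lemma~\ref{lem:cheb} gives
\begin{equation}\label{eq:det}
\Lambda^\eps(s)=\mathcal L^\eps(s)+n\alpha_0-\sum_{k\ge1}\eps^k\alpha_k\zeta_k+o(1).
\end{equation}

To evaluate the deterministic part, put $a=\sqrt{q_1}$ and $a'=\eps\sqrt{q_2}$. Then $c_\eps=(a+a')(aa'-1)/(aa')$ and
\[
\eps^k\zeta_k=\frac N{d_1d_2}\left[(a^2-a'^2)(-a'/a)^k+(a^2a'^2-1)(aa')^{-k}\right].
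\]
Summing geometric series, and using $\sum_kk^2z^k=z(1+z)/(1-z)^3$, we find
\[
\sum_{k\ge1}\eps^k\zeta_k=n,\qquad
\sum_{k\ge1}k^2\eps^k\zeta_k=\frac{Naa'}{d_1d_2}\left[\frac{(aa'+1)^2}{(aa'-1)^2}-\frac{(a-a')^2}{(a+a')^2}\right]=4K_\eps^3.
\]
Expanding $\cos(k\phi)$ in the definition of $\alpha_k$ gives
\[
\alpha_k=\alpha_0-\tfrac12k^2\beta+O(k^4\theta^{-5/2}),\qquad
\beta=\frac1{2\pi}\int_{-\pi}^\pi\phi^2e^{\theta(\cos\phi-1)}d\phi\sim\frac{\theta^{-3/2}}{\sqrt{2\pi}}.
\]
Since $\sum_kk^4|\zeta_k|=O(n)$, the deterministic part of \eqref{eq:det} is $2K_\eps^3\beta+O(n\theta^{-5/2})$. This tends to $s^{-3/2}/(2\sqrt\pi)$.
\end{proof}

Define
\[
\Psi(\bs)=\sum_{P\subset[p]}\Phi\big((s_i)_{i\in P}\big)\prod_{i\notin P}\frac{s_i^{-3/2}}{2\sqrt\pi}.
\]

\begin{proposition}\label{prop:cond}
Let $\Pi=\prod_{i=1}^p\Lambda^{\eps_i}(s_i)$. Then $\E[\1_\Omega\Pi\mid Y=0]\to\Psi(\bs^+)\Psi(\bs^-)$.
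\end{proposition}
\begin{proof}
On $\Omega$, the variable $Y$ is a fixed affine function of $\tilde Z_1,\dots,\tilde Z_{j_0}$. By Proposition~\ref{prop:moments}, all moments of these variables and of the $\mathcal L^\eps(s)$ are bounded in $n$. By the Cauchy--Schwarz inequality, inserting $\1_\Omega$ in that proposition changes the expectation by $o(1)$. Moreover, $\E[\1_\Omega f(Y)]\to\E f(Y_\infty)$ for every $f$ of polynomial growth, by uniform integrability.

Proposition~\ref{prop:moments} and Lemma~\ref{lem:laplace} now give
\begin{equation}\label{eq:poly}
\E[\1_\Omega\Pi f(Y)]\to\Psi(\bs^+)\Psi(\bs^-)\,\E f(Y_\infty)
\end{equation}
for every polynomial $f$. Since $Y_\infty$ has exponential moments, polynomials are dense in $L^2$ of its law. For a polynomial $f$,
\[
\limsup_n\big|\E[\1_\Omega\Pi\,(\1_{Y=0}-f(Y))]\big|^2\le C\,\E\big(\1_{Y_\infty=0}-f(Y_\infty)\big)^2,
\]
with $C$ independent of $f$. So \eqref{eq:poly} also holds for the indicator of $\{0\}$. Divide by $\P(Y=0)$.
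\end{proof}

\subsection{Comparison with a sign matrix}\label{sec:sign}

In this subsection only, $X$ is an $n\times n$ matrix of independent uniform signs. We view it as a signing of the complete bipartite graph, so that $m=d_1=d_2=n$, $N=n^2$, $q=n-1$ and $K=K_+\sim(n/4)^{1/3}$. Put $x_i=K^2(\sigma_i^2-4q)/q$ for $1\le i\le n$, and $\Lambda(s)=\sum_ie^{sx_i}$. By Theorem~\ref{thm:sos}, the process $(x_i)$ converges to $(\fa_i)$. The next lemma is essentially the calculation of \cite{FS}, which we redo in our conventions.

\begin{lemma}\label{lem:sign}
There is an event $\Omega'$ with $\P(\Omega')\to1$ such that $\E[\1_{\Omega'}\prod_i\Lambda(s_i)]\to\Psi(\bs)$ for all $\bs$.
\end{lemma}
\begin{proof}
No centering or truncation is needed. For the signed matrix $B$, put $Z_k=\frac12q^{-k}\Tr B^{2k}$. As in Lemma~\ref{lem:cheb}, $Z_k=2\sum_{i=1}^nT_k(y_i)+\zeta_k$. The expectation of $Z_{k_1}\cdots Z_{k_p}$ counts the tuples of closed non-backtracking walks that use each edge an even number of times, with weight $q^{-1/2}$ per step. Let $H$ be their union, and define $g,S,v,r$ and $\Sigma_g(k)$ as before. Only the bound on $\Sigma_g(k)$ needs a new argument, because the degrees are now unbounded.

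Put $\hat r=3g+p$ and $\Delta=\hat r-r$. Then $\Delta\ge\sum_x\max(\deg x-3,0)$. Choose $S$ in at most $(2n)^v/v!$ ways. Choose the lengths of the chains, in order of first traversal, in at most $(2pk)^r/r!$ ways. There are at most $C^r$ choices for the degrees on $S$, the starting vertices, and the order in which first traversals, second traversals and ends of walks occur. Here traversals are numbered across all walks. Now follow the walks.
\begin{itemize}
\item A first traversal of length $\ell$ has at most $vn^{\ell-1}$ choices. We charge to it the weight $q^{-\ell}$ of the first two traversals. The product over all chains is at most $2(v/n)^r$.
\item A second traversal leaving $x$ has at most $\deg x$ choices. At most $\deg x$ of them leave $x$, and there are $r$ in all. Their contribution is at most
\[
\min\Big(\prod_{x\in S}(\deg x)^{\deg x},\,(2r)^r\Big)\le C^r\hat r^{\min(\Delta,r)}.
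\]
\item Each of the at most $2r$ runs of later traversals contributes at most $\sum_{j\ge0}(2r/\sqrt q)^j\le2$, since $r\le Ck_*$.
\end{itemize}
Using $\hat r\le Ck$ and $\min(\Delta,r)\le\hat r/2$, the total for given $v$ is at most
\[
C^{\hat r}n^{-g}\hat r^{g}(k/\hat r)^{\hat r}(\hat r^2/k)^{\min(\Delta,r)}\le C^{\hat r}n^{-g}\hat r^g\max\big(k/\hat r,\sqrt k\big)^{\hat r}.
\]
Since $\hat rk^{3/2}/n\le Cn^{-1/8}$ for $k\le k_*$, it follows that
\[
\Sigma_g(k)\le Ck^p\left[(Ck^3/n)^g(g+1)^{-2g}+2^{-g}\right].
\]
This suffices for the dominated convergence in Proposition~\ref{prop:moments} and for the bound on $\E Z_{k_0}^2$.

For fixed $g$, the same count shows that we may neglect the tuples with $\Delta>0$, with a chain of length at most $\log^2n$, or with a third traversal. The remaining tuples are subdivided $p$-diagrams. For each choice of sides and lengths, their placements have total weight $(1+o(1))n^{-g}$. Summing over sides gives $(4/n)^g\sim K^{-3g}$. So the joint moments of the sums $\sum_{k\le k_*}\alpha_kZ_k$ converge to $\Phi(\bs)$.

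The proof of Lemma~\ref{lem:laplace} now applies with $\Omega'=\{Z_{k_0}\le n\}$. Its identities for $\zeta_k$ hold for all degrees, and again $\sum_kk^4\zeta_k=O(n)$. We insert $\1_{\Omega'}$ by the Cauchy--Schwarz inequality, as before.
\end{proof}

\subsection{Proof of the main result, Theorem~\ref{thm:main}}

We work conditionally on $Y=0$; the case $j_0=1$ is $\Gg$. The event $\Omega$ still has probability tending to one, so we may condition on it too. If $d_1=d_2$, omit the sign $-$ in what follows.

By Proposition~\ref{prop:cond}, each $\Lambda^\pm(s)$ has bounded moments of all orders. The number of points $x_i^\pm\ge x$ is at most $e^{-x}\Lambda^\pm(1)$. Hence the pair of point processes is tight, and its limit points have no mass at $+\infty$. Pass to a subsequence along which the pair converges to $(\xi^+,\xi^-)$.

The points with $|x_i^\pm|>u$ contribute at most $e^{-su/2}(\Lambda^\pm(s/2)+\Lambda^\pm(2s))$ to $\Lambda^\pm(s)$. So the Laplace transforms converge jointly in distribution, and uniform integrability gives
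\begin{equation}\label{eq:limit}
\E\prod_{i=1}^p\int e^{s_ix}\,\xi^{\eps_i}(dx)=\Psi(\bs^+)\Psi(\bs^-).
\end{equation}
The same argument applies to the sign matrix. By Lemma~\ref{lem:sign} and Theorem~\ref{thm:sos}, it gives
\[
\Psi(\bs)=\E\prod_{i=1}^p\sum_je^{s_i\fa_j}.
\]

A measure on $\mathbb R^p$ is determined by its Laplace transform on $(0,\infty)^p$, if that is finite. So \eqref{eq:limit} shows that $(\xi^+,\xi^-)$ has the same mixed moment measures as the pair $((\fa_i^+),(\fa_i^-))$. In particular, the numbers of points in finitely many half-lines have the same joint moments for the two pairs. For the Airy processes these numbers have exponential moments, by Section~\ref{sec:airy}, so the moments determine their joint law.

Thus every subsequential limit is a pair of independent Airy processes. These have infinitely many points and no fixed atoms, so the $j$ largest points of each process converge jointly. \qed

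\section{Application: Ramanujan bigraphs}\label{sec:ram}

Following Hashimoto \cite{Has}, call a biregular bipartite graph a \emph{Ramanujan bigraph} if
\[
\lambda_-\le\sigma_n\le\sigma_2\le\lambda_+.
\]
By \eqref{eq:charpoly}, this is equivalent to $|\lambda_2(B)|\le\sqrt q$. Such a graph is connected, since $d_1d_2-\lambda_+^2=(q-1)^2>0$.

Marcus, Spielman and Srivastava \cite{MSS} proved that there are infinite families satisfying the upper bound for all degrees; see also Gribinski and Marcus \cite{GM}. As noted in \cite{EFMP}, their method does not guarantee the lower bound. Infinite families satisfying both bounds have been obtained arithmetically for special pairs such as $(p^3+1,p+1)$ with $p$ prime; see Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP} and the references there.

\begin{corollary}\label{cor:ram}
The probability that $G\sim\Gg$ is a Ramanujan bigraph tends to $F_1(0)^2\approx0.69$ if $d_1>d_2$, and to $F_1(0)\approx0.83$ if $d_1=d_2$. Moreover, fix $j_0$. For all $d_1\ge d_2\ge2$ with $d_1\ge3$, and all large $n$ with $d_2\mid nd_1$, there is a $(d_1,d_2)$-regular Ramanujan bigraph with $|V_1|=n$ and girth greater than $2j_0$.
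\end{corollary}
\begin{proof}
If $d_1>d_2$, the event in question is $\{x_1^+\le0,\ x_1^-\le0\}$. If $d_1=d_2$, it is $\{x_1^+\le0\}$. Apply Theorem~\ref{thm:main} and the continuity of $F_1$, using the conditioned model for the last assertion.
\end{proof}

\section{Application: Regular graphs and hypergraphs}\label{sec:hyper}

A hypergraph is \emph{linear} if any two hyperedges share at most one vertex. The incidence graphs of linear $d_1$-regular, $d_2$-uniform hypergraphs on $n$ vertices are the $(d_1,d_2)$-regular bipartite graphs of girth greater than four. Every such hypergraph arises from the same number of matchings, and its adjacency matrix is $XX^*-d_1I$. Theorem~\ref{thm:main} with $j_0=2$ therefore gives the following.

\begin{corollary}
Fix $d_1>d_2\ge2$. Let $\mu_1\ge\dots\ge\mu_n$ be the adjacency eigenvalues of a uniformly random linear $d_1$-regular, $d_2$-uniform hypergraph. Then
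\[
\left(\frac{K_+^2}q\big(\mu_2-(d_2-2)-2q\big),\ \frac{K_-^2}q\big((d_2-2)-2q-\mu_n\big)\right)\Rightarrow(\fa_1^+,\fa_1^-).
\]
\end{corollary}

For $d_2=2$ and $d_1=d$, this is the uniformly random simple $d$-regular graph. Here $c_2=0$, and $K_\pm^3=nd(d-1)/(d-2)^2$. We recover the limit law of Huang, McKenzie and Yau \cite{HMY}, with their scaling constant, by a different method. Their work also contains quantitative estimates, including eigenvalue rigidity, that our argument does not give.

\appendix
\section{List of symbols}\label{sec:symbols}

\begin{tabular}{lp{0.76\textwidth}}
$N$ & number of edges, $nd_1=md_2$\\
$q_j$, $q$ & $d_j-1$ and $\sqrt{q_1q_2}$\\
$\sigma_i$, $\lambda_\pm$ & singular values of $X$ and the edges of their limiting support\\
$K_\pm$, $x_i^\pm$ & edge scales and rescaled singular values\\
$Z_k$, $\tilde Z_k$ & normalized non-backtracking trace and its truncation\\
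$k_*$ & largest half-length of a circuit, $\lfloor n^{0.35}\rfloor$\\
$R$, $D_i$ & repeated pairs of a term, and those repeated within circuit $i$\\
$g$, $v$, $r$, $r'$ & excess, size of $S$, number of chains, number of main chains\\
$\Lambda^\pm$, $\mathcal L^\pm$ & Laplace transforms and their approximations by traces\\
$\Phi$, $\Psi$ & limiting moments of $\mathcal L^\pm$ and of $\Lambda^\pm$
\end{tabular}

\begin{thebibliography}{99}
\bibitem{Alon} N. Alon, Eigenvalues and expanders, \emph{Combinatorica} 6 (1986).
\bibitem{Bass} H. Bass, The Ihara--Selberg zeta function of a tree lattice, \emph{Internat. J. Math.} 3 (1992).
\bibitem{BBK} F. Benaych-Georges, C. Bordenave and A. Knowles, Spectral radii of sparse random matrices, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{Bol} B. Bollob\'as, \emph{Random Graphs}, 2nd ed., Cambridge University Press, 2001.
\bibitem{Bor} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).
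\bibitem{BC} C. Bordenave and B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, \emph{Ann. of Math.} 190 (2019).
\bibitem{Bow} L. Bowen, Strong convergence of the degree regular block model by the polynomial method, arXiv:2612.17118.
\bibitem{BDH} G. Brito, I. Dumitriu and K. D. Harris, Spectral gap in random bipartite biregular graphs and applications, \emph{Combin. Probab. Comput.} 31 (2022). Theorem numbers refer to arXiv:1804.07808.
\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, A new approach to strong convergence, arXiv:2405.16026.
\bibitem{EFMP} S. Evra, B. Feigon, K. Maurischat and O. Parzanchevski, Ramanujan bigraphs, arXiv:2312.06507.
\bibitem{FM} Z. Fan and A. Montanari, How well do local algorithms solve semidefinite programs?, \emph{Proc. STOC} (2017).
\bibitem{FS} O. N. Feldheim and S. Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, \emph{Geom. Funct. Anal.} 20 (2010).
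\bibitem{FL} K. Feng and W.-C. W. Li, Spectra of hypergraphs and applications, \emph{J. Number Theory} 60 (1996).
\bibitem{FR} P. J. Forrester and E. M. Rains, Interrelationships between orthogonal, unitary and symplectic matrix ensembles, in \emph{Random Matrix Models and Their Applications}, MSRI Publ. 40 (2001).
\bibitem{Fri} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{GM} A. Gribinski and A. W. Marcus, Existence and polynomial time construction of biregular, bipartite Ramanujan graphs of all degrees, arXiv:2108.02534.
\bibitem{Has} K. Hashimoto, Zeta functions of finite graphs and representations of $p$-adic groups, \emph{Adv. Stud. Pure Math.} 15 (1989).
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.
\bibitem{HX} J. Huang and R. Xu, Local law and eigenvector delocalization for random lifts, arXiv:2610.37463.
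\bibitem{HY} J. Huang and H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{LS} E. Lubetzky and A. Sly, Cutoff phenomena for random walks on random regular graphs, \emph{Duke Math. J.} 153 (2010).
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, \emph{Ann. of Math.} 182 (2015).
\bibitem{MNS} S. J. Miller, T. Novikoff and A. Sabelli, The distribution of the largest nontrivial eigenvalues in families of random regular graphs, \emph{Experiment. Math.} 17 (2008).
\bibitem{Sos1} A. Soshnikov, Universality at the edge of the spectrum in Wigner random matrices, \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{Sos2} A. Soshnikov, A note on universality of the distribution of the largest eigenvalues in certain sample covariance matrices, \emph{J. Stat. Phys.} 108 (2002).
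\bibitem{TW} C. A. Tracy and H. Widom, On orthogonal and symplectic matrix ensembles, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{WF} Y. Watanabe and K. Fukumizu, Graph zeta function in the Bethe free energy and loopy belief propagation, \emph{Adv. Neural Inf. Process. Syst.} 22 (2009).
\bibitem{Zhu} Y. Zhu, On the second eigenvalue of random bipartite biregular graphs, \emph{J. Theoret. Probab.} 36 (2023).
\end{thebibliography}

\end{document}
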